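\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{tm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{fact}[dfn]{Fact}
\newtheorem*{tm*}{Theorem}
\swapnumbers
\theoremstyle{remark}
\newtheorem{clm}{Claim}
\newtheorem{clmtwo}{Claim}

\newcommand{\om}{\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\rest}{\!\upharpoonright\!}
\newcommand{\sats}{\models}
\newcommand{\conc}{{}^\frown}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Ult}{\mathrm{Ult}}
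\newcommand{\rg}{\mathrm{rg}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\PCW}{\mathsf{PCW}}
\newcommand{\Avec}{\vec{A}}

\title{An iterability obstruction for $\kappa^{+\omega}$-supercompactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the theory of mice, in its relativized form, cannot be continued past the finite levels of supercompactness. Assume that there are a supercompact cardinal and a proper class of Woodin cardinals. Then for every hierarchy of premice which satisfies the comparison theorem, there is a countable sequence of self-justifying systems relative to which the least mouse with a $\kappa^{+\om}$-supercompact cardinal $\kappa$ does not exist. Here mice are required to have universally Baire iteration strategies. Nothing is assumed about indexing, amenability, the initial segment condition or self-iterability. For full supercompactness, comparison and iterability can be replaced by ordinal definability in a model of determinacy. We also show that a weak extender model for supercompactness, over which small sets are generic, contains a real which is not ordinal definable in this sense.
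\end{abstract}

\tableofcontents

\section{Introduction}

Mice with short extenders can have superstrong and subcompact cardinals, but for a cardinal $\kappa$ which is $\kappa^+$-supercompact one needs long extenders. Fine structure at that level has been developed by Woodin, by Neeman and Steel \cite{ns}, and by Schlutzenberg \cite{isc}, whose hierarchy retains most of the features of the short extender theory. Woodin's work covers $\kappa^{+n}$-supercompactness for each $n<\om$. In each case there is a comparison theorem, and the existence of the mice comes down to iterability. The hope behind this work is that some further hierarchy, together with a proof of iterability, will produce mice with supercompact cardinals.

The first level not covered is $\kappa^{+\om}$-supercompactness. Woodin \cite{midrasha} showed that it cannot be reached by a hierarchy whose levels are amenable and sound. He also showed that certain backgrounded coherent sequences satisfying comparison cannot yield a weak extender model for supercompactness. Very recently, Poveda \cite{poveda} proved Tower Sealing from a supercompact cardinal and a proper class of Woodin cardinals, and so refuted the Ultimate-$L$ conjecture. By his theorem, a model of these hypotheses cannot \emph{believe} that each of its reals lies in a mouse with a universally Baire strategy; compare the Sealing Dichotomy of \cite{sealing}. These results leave a natural way forward. The levels of the hierarchy need not be amenable, and a pure extender mouse is not given its own iteration strategy, so it might be iterable without knowing that it is.

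We will show that this way cannot lead to an existence theorem of the usual kind. The standard constructions of mice relativize: given a countable sequence $\Avec=\langle A_\xi\rangle_{\xi<\beta}$ of self-justifying systems of universally Baire sets, they produce mice over $\beta$ which capture each $A_\xi$. Such operator mice (see \cite{operator}) are what the core model induction runs on. We consider an arbitrary hierarchy of $\Avec$-premice. Call a premouse \emph{minimal} if it is a least level modelling $\ZFC$ together with ``some $\kappa$ is $\beth_\om(\kappa)$-supercompact''; under GCH this is $\kappa^{+\om}$-supercompactness. Our only demand on the hierarchy is that it \emph{satisfies comparison}, in the weak sense that any two $(\om_1+1)$-iterable minimal $\Avec$-premice have the same theory. The precise definitions are in \S\ref{subsec:hierarchies}.

\begin{tm*}[\ref{tm:no_mice}]
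Suppose there are a proper class of Woodin cardinals and a cardinal $\delta$ which is $\beth_\om(\delta)$-supercompact. Fix a hierarchy which satisfies comparison. Then there is a sequence $\Avec=\langle A_\xi\rangle_{\xi<\om_1}$ of self-justifying universally Baire sets such that for club many $\beta<\om_1$, no minimal $\Avec\rest\beta$-premouse has a universally Baire iteration strategy.
\end{tm*}

So in the presence of the large cardinals which the mice are meant to capture, comparison and existence cannot both hold at the first infinite level of supercompactness. For full supercompactness one need not mention premice at all. The theory of a mouse is ordinal definable in any model of determinacy containing its strategy, and this much canonicity is already impossible:

\begin{tm*}[\ref{tm:no_canonical}]
Suppose there are a proper class of Woodin cardinals and a supercompact cardinal. Then there is a sequence $\Avec=\langle A_\xi\rangle_{\xi<\om_1}$ of self-justifying universally Baire sets such that the following holds for club many $\beta<\om_1$. If $N$ is a transitive model of these same hypotheses which captures $\Avec\rest\beta$, then the theory of $N$ in parameters below $\beta$ is not ordinal definable from $\Avec\rest\beta$ in $L(C,\RR)$, for any universally Baire set $C$.
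\end{tm*}

In contrast, canonical models with a Woodin cardinal exist for every such sequence (Remark \ref{rem:Woodin}). Our last result involves no relativization. Woodin's form of the inner model problem asks for a canonical inner model with the cover, approximation and genericity properties at a supercompact cardinal (see \cite{midrasha,notes}). Poveda's theorem shows that it cannot satisfy $V=\text{Ultimate-}L$. In fact it cannot be a mouse of any kind, pure extender or strategic, with universally Baire strategies for its countable levels:

\begin{tm*}[\ref{tm:wem}]
Suppose there is a proper class of Woodin cardinals, and $\delta$ is inaccessible. Let $N$ be an inner model of $\ZFC$ with the $\delta$-cover, $\delta$-approximation and $\delta$-genericity properties, in which there are a supercompact cardinal and a proper class of Woodin cardinals. Then some real of $N$ is not ordinal definable in $L(C,\RR)$, for any universally Baire set $C$.
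\end{tm*}

The starting point for the proofs is Poveda's discovery that at a supercompact cardinal, an extension by the stationary tower is locally a closed forcing extension of the generic ultrapower. The forcing $\XX$ of \S\ref{subsec:tower} is his, as is the device of working at a level of cofinality $\om$. We give a direct proof of genericity which needs only $\beth_\om(\delta)$-supercompactness (Theorem \ref{tm:generic}). From it we deduce that if $t_\beta$ is the theory of the minimal $\Avec\rest\beta$-mouse, then almost all the $t_\beta$ are restrictions of one theory $t$ (Theorem \ref{tm:coherence}). The main argument uses this twice. We choose $A_\beta$ to code the strategy of the $\beta$th mouse. In $V$, the theory $t$ then describes a model $N$ which captures the strategies of its own countable hulls. Repeating the argument inside $N$ puts $t$ into $N$, contradicting the undefinability of truth.

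We do not rule out the existence of an individual, unrelativized mouse with a supercompact cardinal. What we show is that no proof of its existence can relativize, and that such a mouse cannot be as close to $V$ as in Theorem \ref{tm:wem}. The argument gives no obstruction at the finite levels, and so does not conflict with \cite{ns} or \cite{isc}.

\subsection{Notation}

We work in $\ZFC$, and $\PCW$ abbreviates ``there is a proper class of Woodin cardinals''. We write $\RR=\om^\om$, and for $A\sub\RR$ and $n<\om$, $(A)_n=\{x\mid\langle n\rangle\conc x\in A\}$. The projection of a tree $T$ is $p[T]$. The collection of sets of hereditary size ${<\lambda}$ is $H(\lambda)$, and $\HC=H(\om_1)$. We write $[X]^{\om}$ for the set of countable subsets of $X$, and $j``X$ for the pointwise image. We fix a standard coding of elements of $\HC$ by reals. For an infinite ordinal $\beta$, a \emph{$\beta$-theory} is a set $t\sub\om\times\beta^{<\om}$, and $t\rest\alpha=t\cap(\om\times\alpha^{<\om})$. A subset $x$ of $\om$ is identified with the theory $x\times\{\emptyset\}$.

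\section{Mice and certificates}

In this section we isolate the one consequence of comparison that we need.

\subsection{Universally Baire sets}

\begin{dfn}
Let $\mu$ be an infinite cardinal. A \emph{$\mu$-code} is a pair $c=(T,U)$ of trees on $\om\times\gamma$, for some $\gamma$, whose projections are complementary in every extension $W$ by a poset of size $\leq\mu$. It is a code \emph{for} $p[T]$, and we write $c^W=p[T]^W$. A set of reals is \emph{universally Baire} (\emph{uB}) iff it has a $\mu$-code for every $\mu$.
\end{dfn}

Disjointness of projections is absolute. So all $\mu$-codes for $A$ give the same set in such a $W$, and we denote it $A^W$.

An \emph{$\eta$-complete homogeneity system} is a family $\langle\mu_s\rangle_{s\in\om^{<\om}}$ such that for some set $Z$, each $\mu_s$ is an $\eta$-complete ultrafilter on $Z^{|s|}$, and $\mu_t$ projects to $\mu_s$ when $s\sub t$. A set $A$ is \emph{$\eta$-homogeneous} iff for some such system, $A$ is the set of $x$ such that the direct limit of the models $\Ult(V,\mu_{x\rest n})$ is wellfounded.

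The following results are due to Martin, Solovay, Steel and Woodin; see \cite[\S3.3]{larson} and \cite{dmt}.

\begin{fact}\label{fact:uB}
Assume $\PCW$. Then:
\begin{enumerate}
\item\label{item:closure} The uB sets are closed under complements, countable unions, continuous preimages and real quantifiers. Every uB set has a scale whose norm relations are uB. Hence uB relations can be uniformized by functions with uB graphs.
\item\label{item:elem} If $B$ is uB then $(\HC,\in,B)\preccurlyeq(\HC^{W},\in,B^W)$ for every set generic extension $W$.
\item\label{item:sharp} If $C$ is uB then the sharp $C^\#$ of $L(C,\RR)$ exists and is uB, every set of reals in $L(C,\RR)$ is uB, and $L(C,\RR)\sats\AD$.
\item\label{item:abs} For each formula $\varphi$ and $x\in\HC$, the statement ``there is a uB set $B$ such that $(\HC,\in,B)\sats\varphi(x)$'' is absolute between $V$ and its set generic extensions.
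\item\label{item:hom} A set is uB iff it is $\eta$-homogeneous for all $\eta$.
\end{enumerate}
\end{fact}

\begin{dfn}
A collection $\mathscr{C}$ of uB sets is \emph{cofinal} iff every uB set has the form $(A)_0$ for some $A\in\mathscr{C}$. A set $A$ is \emph{self-justifying} iff for each $n$, the complement of $(A)_n$ and the norm relations of a scale on $(A)_n$ occur among the sets $(A)_m$, at places given by a fixed recursive scheme.
\end{dfn}

Under $\PCW$, the self-justifying uB sets form a cofinal collection. Our theorems hold for every cofinal collection, so one may impose any further closure conditions that a given notion of operator mouse requires.

\begin{dfn}
A \emph{list} is a sequence $\Avec=\langle A_\xi\rangle_{\xi<\beta}$ of sets of reals, where $\om\leq\beta\leq\om_1$. It is \emph{uB} iff each $A_\xi$ is. If $\beta<\om_1$, let
\[ \Hh(\Avec)=\big(\HC,\in,\beta,\{(\xi,x)\mid x\in A_\xi\}\big),\]
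and let $\Hh(\Avec,B)$ be its expansion by a predicate for $B\sub\RR$.
\end{dfn}

\begin{lem}\label{lem:Skolem}
Assume $\PCW$. Let $\Avec$ be a uB list of length $\beta<\om_1$, let $B$ be uB, and let $z$ be a real which codes, possibly among other things, a bijection $e:\om\to\beta$. Then there is a uB set $D$ such that:
\begin{enumerate}
\item\label{item:read} $(D)_0=B$ and $(D)_1=\{\langle k,z(k)\rangle\conc x\mid k<\om,\ x\in\RR\}$, and
\item\label{item:sub} if $K$ is a transitive model of $\ZFC$ and $D\cap K\in K$, then $z\in K$ and $\HC^K$ is the universe of an elementary substructure of $\Hh(\Avec,B)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $E$ be the uB set with $(E)_n=A_{e(n)}$. Consider second order arithmetic with predicates for $E$ and $B$. By Fact \ref{fact:uB}(\ref{item:closure}), it has a complete set of Skolem functions with uB graphs. Coding tuples by single reals, list them as $f_n:\RR\to\RR$ for $1\leq n<\om$. Let $f_0$ be constant with value $z$. Put $(D)_0=B$ and
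\[ (D)_{n+1}=\{\langle k,m\rangle\conc x\mid f_n(x)(k)=m\}. \]
If $D\cap K\in K$ then $K$ is closed under each $f_n$. So $z\in K$, and $\RR\cap K$ is elementary in $\RR$ with respect to $E$ and $B$. The structure $\Hh(\Avec,B)$ is interpreted in the reals using $E,B,z$, and the same interpretation over $\RR\cap K$ gives its restriction to $\HC^K$.
\end{proof}

\subsection{Hierarchies}\label{subsec:hierarchies}

Fix a recursive language $\mathscr{L}$ containing $\in$, a binary relation symbol $<$, and constants $\dot\delta,\dot c$. It may contain other symbols, for example for an extender sequence and an operator. Fix a recursive enumeration $\langle\varphi_n\rangle_{n<\om}$ of its formulas.

\begin{dfn}\label{dfn:model}
Let $\Avec$ be a list of length $\beta$. An \emph{$\Avec$-model} is an $\mathscr{L}$-structure $N$ on a transitive set such that, writing $\delta=\dot\delta^N$:
\begin{enumerate}
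\item $(N,\in)\sats\ZFC$, and $<^N$ wellorders $N$,
\item\label{item:sc} $N\sats$ ``$\delta$ is $\beth_\om(\delta)$-supercompact'',
\item\label{item:codes} $\dot c^N$ is a sequence $\langle(T^N_\xi,U^N_\xi)\rangle_{\xi<\beta}$ of $\beth_{\om+1}(\delta)$-codes in the sense of $N$, and
\item\label{item:correct} in $V$, we have $p[T^N_\xi]\sub A_\xi$ and $p[U^N_\xi]\cap A_\xi=\emptyset$ for all $\xi<\beta$.
\end{enumerate}
Clauses \ref{item:codes} and \ref{item:correct} are what we mean by saying that $N$ \emph{captures} $\Avec$. We say that $N$ is \emph{large} iff also $N\sats\PCW+$``$\delta$ is supercompact''. The \emph{theory} of $N$ is
\[ t^N=\{(n,s)\in\om\times\beta^{<\om}\mid N\sats\varphi_n(s)\}.\]
\end{dfn}

The wellorder provides definable Skolem functions. The transitive collapse of the hull of $\beta$ in $N$ is again an $\Avec$-model, with the same theory; clause \ref{item:correct} persists because the collapsed trees embed into the original ones.

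Operator mice are often presented as having term relations for the $A_\xi$, which stay correct in collapses of elementary substructures. This gives clauses \ref{item:codes} and \ref{item:correct}: use the trees of attempts to build such a substructure, a generic over its collapse, and a real inside (respectively, outside) the interpreted term.

\begin{dfn}\label{dfn:hierarchy}
A \emph{hierarchy} consists of formulas which define over $\Hh(\Avec)$, uniformly for countable lists $\Avec$:
\begin{enumerate}[label=--]
\item a set of countable $\Avec$-models, called the \emph{minimal $\Avec$-premice}, and
\item for each of these, the countable positions of an iteration game, and which of them are losses for player II.
\end{enumerate}
The rules of the game are arbitrary, except that it has, provably in $\ZFC$, the following form. A position is a sequence of moves, which determines a tree order on its length. The union of an increasing countable chain of positions is a position. At limit stages, player II must choose a cofinal branch of the tree order.

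An \emph{$\om_1$-strategy} is a strategy with which player II never loses at a countable stage. It is an \emph{$(\om_1+1)$-strategy} iff every tree of length $\om_1$ according to it has a cofinal branch. A set $B\sub\RR$ \emph{codes} the strategy iff the sets coded by members of $B$ are exactly the countable positions according to it. The strategy is \emph{uB} iff it is coded by a uB set.

The hierarchy \emph{satisfies comparison} iff $\ZFC$ proves that for every countable list $\Avec$, if $P,Q$ are minimal $\Avec$-premice with $(\om_1+1)$-strategies, then $t^P=t^Q$.
\end{dfn}

\begin{rem}
In the intended application one has some notion of $\Avec$-premouse over $\beta$. The minimal ones are those which model the first order part of Definition \ref{dfn:model}, with the least choices of constants, and have no proper segment doing so. A comparison theorem like \cite[Theorem 3.1]{isc} then gives the property above. Indeed, by minimality neither last model is a proper segment of the other, by soundness neither main branch drops, and the iteration maps are elementary and fix $\beta$ pointwise. Any iterable $\Avec$-premouse modelling $\ZFC$ and the large cardinal hypothesis has an iterable minimal initial segment.
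\end{rem}

\subsection{Certificates}

\begin{dfn}\label{dfn:certificate}
Fix a formula $\psi(v)$ in the language of the structures $\Hh(\Avec,B)$. Let $\Avec$ be a list of length $\beta<\om_1$ and let $t$ be a $\beta$-theory. We say that $B$ is a \emph{$\mu$-certificate for $t$ over $\Avec$} iff $B$ and all $A_\xi$ have $\mu$-codes, and every extension $W$ by a poset of size $\leq\mu$, including $W=V$, satisfies
\[ \Hh\big(\langle A_\xi^W\rangle_{\xi<\beta},B^W\big)\sats\psi(t).\]
It is a \emph{local certificate} iff this holds for all infinite $\mu<\beth_\om$, and a \emph{certificate} iff it holds for all infinite $\mu$.

We say that $\psi$ has \emph{local uniqueness} iff $\ZFC$ proves that over each countable list, at most one $t$ has a local certificate. We say that $\psi$ has \emph{global uniqueness} iff $\ZFC+\PCW$ proves that over each countable list, at most one $t$ has a certificate.
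\end{dfn}

Under $\PCW$, if $\Avec$ and $B$ are uB and $\Hh(\Avec,B)\sats\psi(t)$, then $B$ is a certificate for $t$, by Fact \ref{fact:uB}(\ref{item:elem}).

\begin{lem}\label{lem:comparison}
Given a hierarchy which satisfies comparison, let $\psi(t)$ say ``there is a minimal $\Avec$-premouse $P$ such that $t^P=t$ and $B$ codes an $\om_1$-strategy for $P$''. Then $\psi$ has local uniqueness.
\end{lem}
\begin{proof}
It suffices to see that the strategy coded by a local certificate $B$ is an $(\om_1+1)$-strategy. This is the usual argument. Let $\mathcal{T}$ be according to it, of length $\om_1$, and let $W$ be a $\Col(\om,\om_1)$-extension. In $W$, the set $B^W\supseteq B$ codes an $\om_1$-strategy, and $\mathcal{T}$ is countable and according to that strategy. The cofinal branch which it chooses is definable from $\mathcal{T}$ and a code for $B$. So it is in $V$, by the homogeneity of the collapse.
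\end{proof}

The same argument extends strategies to all trees and stacks of size ${<\beth_\om}$. So it would make no difference if the comparison theorem required that much iterability.

\begin{dfn}
Let $\Avec$ be a uB list of length $\beta<\om_1$. A $\beta$-theory $t$ is \emph{canonical over $\Avec$} iff there is a uB set $C$ such that $\Avec\in L(C,\RR)$ and $t$ is ordinal definable from $\Avec$ in $L(C,\RR)$. A set $x\sub\om$ is \emph{canonical} iff it is ordinal definable in $L(C,\RR)$ for some uB set $C$.
\end{dfn}

\begin{lem}\label{lem:canonical}
There are formulas $\psi_0,\psi_1$ with global uniqueness such that, assuming $\PCW$, the following hold for every uB list $\Avec$ of length $\beta<\om_1$.
\begin{enumerate}
\item If the theory of some large $\Avec$-model is canonical over $\Avec$, then the theory of some large $\Avec$-model has a $\psi_0$-certificate over $\Avec$.
\item If there is a $\beta$th canonical subset of $\om$, in a certain wellorder independent of $\Avec$, then it has a $\psi_1$-certificate over $\Avec$.
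\end{enumerate}
\end{lem}
\begin{proof}
Assume $\PCW$. By Fact \ref{fact:uB}(\ref{item:sharp}), Wadge's lemma and the wellfoundedness of the Wadge order, the models $L(C,\RR)$ with $C$ uB are wellordered by inclusion. Those contained in $L(C,\RR)$ are exactly the models $L(D,\RR)$ for sets of reals $D\in L(C,\RR)$. Order the theories $t$ which are canonical over $\Avec$, first by the least of these models witnessing this, and then by the standard order of ordinal definability from $\Avec$ in that model. Call this wellorder $\prec$. If $C$ is uB and $\Avec\in L(C,\RR)$, then $L(C,\RR)$ defines an initial segment of $\prec$ uniformly from $\Avec$, and these initial segments exhaust $\prec$.

The statement ``$B=C^\#$ for some $C\sub\RR$'' is first order over $(\HC,\in,B)$ (as in \cite{solovay}). From $B$ one can read off $C$, and the truth in $L(C,\RR)$ of statements about $C$ and reals. The statement ``$t$ is the theory of a large $\Avec$-model'' is first order over $\Hh(\Avec)$, since the model can be taken countable. Let $\psi_0(t)$ say that:
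\begin{enumerate}[label=--]
\item $B=C^\#$, where for some bijection $e:\om\to\beta$ we have $((C)_0)_n=A_{e(n)}$ for all $n$, and
\item in the initial segment of $\prec$ defined by $L(C,\RR)$, $t$ is the first theory of a large $\Avec$-model.
\end{enumerate}
Then $t$ has a $\psi_0$-certificate over $\Avec$ iff it is the $\prec$-least such theory. For $\psi_1$, define the wellorder in the same way for subsets of $\om$, without the parameter $\Avec$, and let $\psi_1(t)$ say that $B=C^\#$ and $t$ is the $\beta$th element of the initial segment defined by $L(C,\RR)$.
\end{proof}

\begin{rem}\label{rem:Woodin}
Assume $\PCW$, and let $\Avec$ be a countable uB list. If there is a supercompact cardinal, then $\Avec$-models exist: expand $V_\theta$, for a large inaccessible $\theta$. So the issue is only canonicity.

Suppose the $A_\xi$ are self-justifying, and weaken clause \ref{item:sc} of Definition \ref{dfn:model} to ``$\delta$ is Woodin''. Then there is always a model whose theory is canonical over $\Avec$. For work in $L(\Avec,\RR)$. The scales give a sequence $\vec T$ of trees projecting to the sets $A_\xi$ and their complements, which is definable from $\Avec$. By a theorem of Woodin \cite[\S5]{kw}, for a cone of reals $z$, the ordinal $\om_2^{L[\vec T,z]}$ is Woodin in $K_z=\HOD_{\vec T}^{L[\vec T,z]}$. Since $\om_1^V$ is inaccessible in $K_z$, the trees are $\mu$-codes there for all $\mu<\om_1^V$. For $\theta$ as above, the theory of $K_z\cap V_\theta$ is constant on a cone, by Turing determinacy. So it is ordinal definable from $\Avec$.
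\end{rem}

\section{Coherence from supercompactness}

\subsection{The stationary tower}\label{subsec:tower}

We recall the basic properties of the countable tower $\QQ_{<\delta}$; see \cite[\S2.7]{larson}. Its conditions are the sets $a\in V_\delta$ which are stationary in $[\bigcup a]^\om$. We have $b\leq a$ iff $\bigcup a\sub\bigcup b$ and $Y\cap\bigcup a\in a$ for all $Y\in b$. Suppose $\delta$ is Woodin and $G\sub\QQ_{<\delta}$ is generic. Then there is an elementary $j:V\to M\sub V[G]$, with $M$ transitive, such that:
\begin{enumerate}[label=--]
\item $j$ has critical point $\om_1^V$, and $j(\om_1^V)=\delta=\om_1^{V[G]}$,
\item $M$ is closed under $\om$-sequences in $V[G]$,
\item for $a\in\QQ_{<\delta}$, we have $a\in G$ iff $j``\bigcup a\in j(a)$, and
\item each element of $M$ is $j(f)(j``V_\gamma)$ for some $\gamma<\delta$ and some $f\in V$ with domain $[V_\gamma]^\om$.
\end{enumerate}
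Recall also that if $\delta$ is $2^\delta$-supercompact then it is Woodin.

The following is a local form of the main technical result of \cite{poveda}.

\begin{tm}\label{tm:generic}
Let $\lambda>\delta$ be a strong limit cardinal of cofinality $\om$, and suppose that $\delta$ is $\lambda$-supercompact. Then there is a poset $\XX$ of size $\leq2^\lambda$ with the following property. Whenever $G\sub\QQ_{<\delta}$ is generic and $j:V\to M$ is the associated embedding, there is an $M$-generic $F\sub j(\XX)$ in $V[G]$ such that
\[ H(\lambda)^{M[F]}=H(\lambda)^{V[G]}.\]
\end{tm}
\begin{proof}
Write $H=H(\lambda)^V$, so $|H|=\lambda$. Let $\XX$ consist of the countable $X\preccurlyeq(H,\in)$ with $\delta\in X$. Put
\[ Z\leq X\iff X\sub Z\text{ and }Z\cap V_{\sup(X\cap\delta)}\sub X.\]
Let $\mathscr{S}$ be the set of $\sigma\preccurlyeq(H,\in)$ such that $\delta\in\sigma$, $|\sigma|<\delta$, and $\sigma\cap V_\delta=V_\kappa$ for some $\kappa=\kappa_\sigma<\delta$. Since $\delta$ is inaccessible, $\mathscr{S}$ is directed under inclusion and has union $H$.

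Let $G,j,M$ be as in the statement, and let $\sigma\in\mathscr{S}$. Then $j``\sigma$ is an elementary substructure of $j(H)$ containing $j(\delta)$. It is countable in $V[G]$, so it belongs to $M$ and is countable there. So $j``\sigma\in j(\XX)$. We have $\sup(j``\sigma\cap j(\delta))=\sup j``\kappa_\sigma$, and if $j(x)$ has rank below this ordinal then $x\in V_{\kappa_\sigma}\sub\sigma$. So $j``\tau\leq j``\sigma$ whenever $\sigma\sub\tau\in\mathscr{S}$. Therefore the conditions $j``\sigma$, for $\sigma\in\mathscr{S}$, generate a filter $F\sub j(\XX)$, and $\bigcup F=j``H$.

We show that $F$ is $M$-generic. Every dense subset of $j(\XX)$ in $M$ has the form $j(f)(j``V_\gamma)$, where $\gamma<\delta$ and $f(Y)$ is dense in $\XX$ for every $Y\in[V_\gamma]^\om$. Working in $V$, fix such $f,\gamma$, and a condition $a\in\QQ_{<\delta}$. We will find $b\leq a$ forcing that $F$ meets $j(f)(j``V_\gamma)$. Fix $\alpha\in[\gamma,\delta)$ with $\bigcup a\sub V_\alpha$, and let
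\[ E=\Big\{Z\in\XX\Bigm| Z\cap\textstyle\bigcup a\in a\text{ and }Z\in f(Z\cap V_\gamma)\Big\}.\]

\begin{clm}\label{clm:stationary}
$E$ is stationary in $[H]^\om$.
\end{clm}
\begin{proof}
Let $h:H^{<\om}\to H$. Fix cardinals $\langle\lambda_n\rangle_{n<\om}$ cofinal in $\lambda$, and let $h_n=h\cap H(\lambda_n^+)$. Then $h=\bigcup_nh_n$, and $h_n\in H$ because $\lambda$ is a strong limit. Since $a$ is stationary, there is $X\in\XX$ such that $X\cap\bigcup a\in a$, and $X$ contains $\alpha$ and every $h_n$. By density, there is $Z\leq X$ with $Z\in f(X\cap V_\gamma)$. Since $\alpha\in X\cap\delta$, we have $Z\cap V_\alpha=X\cap V_\alpha$, so $Z\in E$. Finally, $Z\preccurlyeq H$ and $Z$ contains every $h_n$, so $Z$ is closed under $h$.
\end{proof}

\begin{clm}\label{clm:reflect}
There is $\sigma\in\mathscr{S}$ such that $V_\alpha\sub\sigma$ and $E\cap[\sigma]^\om$ is stationary in $[\sigma]^\om$.
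\end{clm}
\begin{proof}
Let $i:V\to V'$ witness that $\delta$ is $\lambda$-supercompact, and let $\sigma'=i``H\in V'$. Then $\sigma'\in i(\mathscr{S})$, with $\sigma'\cap i(V_\delta)=V_\delta$. For $Z\in E$ we have $i``Z=i(Z)\in i(E)$. So by Claim \ref{clm:stationary}, $i(E)\cap[\sigma']^\om$ is stationary in $V$, and hence in $V'$. The claim follows by elementarity.
\end{proof}

Fix such a $\sigma$. Choose $Y\in V_\delta$ with $V_\alpha\sub Y$, and a bijection $e:Y\to\sigma$ which is the identity on $V_\alpha$. Let $b=\{y\in[Y]^\om\mid e``y\in E\}$. Then $b\in\QQ_{<\delta}$ and $b\leq a$. If $b\in G$ then $j``Y\in j(b)$, which means that $j``\sigma\in j(E)$. Since $j``\sigma\cap j(V_\gamma)=j``V_\gamma$, this gives
\[ j``\sigma\in F\cap j(f)(j``V_\gamma).\]
So $F$ is $M$-generic.

Now $j``H=\bigcup F\in M[F]$. Taking the transitive collapse, we get that $H$ and $j\rest H$ are in $M[F]$. Hence so is $G=\{a\in\QQ_{<\delta}\mid j``\bigcup a\in j(a)\}$. Every bounded subset of $\lambda$ in $V[G]$ has a name in $H$, so is in $M[F]$. Since $M[F]\sub V[G]$, the two models have the same $H(\lambda)$.
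\end{proof}

\begin{rem}
In Claim \ref{clm:stationary}, we needed to split an arbitrary function on $H$ into countably many pieces which are elements of $H$. The least $\lambda>\delta$ for which this can be done is $\beth_\om(\delta)$. This is why the obstruction appears just past the finite levels.
\end{rem}

\subsection{Coherence}

\begin{tm}\label{tm:coherence}
Let $\Avec$ be a list of length $\om_1$, let $S\sub[\om,\om_1)$ be stationary, and for $\beta\in S$ let $t_\beta$ be a $\beta$-theory and $B_\beta\sub\RR$. Suppose that either:
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{case:local} $\psi$ has local uniqueness, $\delta$ is $\beth_\om(\delta)$-supercompact, and each $B_\beta$ is a $\beth_{\om+1}(\delta)$-certificate for $t_\beta$ over $\Avec\rest\beta$, or
\item\label{case:global} $\psi$ has global uniqueness, $\delta$ is supercompact, $\PCW$ holds, and each $B_\beta$ is a certificate for $t_\beta$ over $\Avec\rest\beta$.
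\end{enumerate}
Then there are an $\om_1$-theory $t$ and a club $C\sub\om_1$ such that $t\rest\beta=t_\beta$ for all $\beta\in S\cap C$.
\end{tm}
\begin{proof}
In case \ref{case:local}, let $\lambda=\beth_\om(\delta)$. In case \ref{case:global}, first fix $\mu_0>\delta$ such that $\Col(\om,\delta)$ forces that every set of reals with a $\mu_0$-code is uB; there is such a $\mu_0$ by Replacement. Then let $\lambda>\mu_0$ be a strong limit of cofinality $\om$. In either case Theorem \ref{tm:generic} applies, and each $B_\beta$ is a $2^\lambda$-certificate. Write $\nu=\om_1^V$, and fix $2^\lambda$-codes $c_\xi$ for $A_\xi$, for $\xi<\nu$.

In any $\Col(\om,\delta)$-extension $W$, the list $\Avec^W=\langle c_\xi^W\rangle_{\xi<\nu}$ is countable. There, call a $\nu$-theory \emph{good} iff it has a local certificate over $\Avec^W$ (in case \ref{case:local}), or a certificate over $\Avec^W$ (in case \ref{case:global}). Since $\PCW$ is preserved by set forcing, in either case $W$ has at most one good theory. Define in $V$
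\[ t=\{u\in\om\times\nu^{<\om}\mid\Col(\om,\delta)\text{ forces that }u\text{ belongs to a good theory}\}.\]
By homogeneity, if $W$ has a good theory then that theory is $t$.

Suppose that $S'=\{\beta\in S\mid t\rest\beta\neq t_\beta\}$ is stationary. Then $S'$ is a condition in $\QQ_{<\delta}$. Let $G$ be generic with $S'\in G$, and let $j,M,\XX,F$ be as in Theorem \ref{tm:generic}. So $\nu\in j(S')$. Let
\[ t^*=j(\langle t_\beta\rangle_{\beta\in S})_\nu.\]
Since $j(t)\rest\nu=t$, we have $t^*\neq t$. Let $g\sub\Col(\om,\delta)$ be $V[G]$-generic, and put
\[ W=V[G][g]\quad\text{and}\quad W'=M[F][g].\]
The poset $\QQ_{<\delta}\times\Col(\om,\delta)$ has size $\delta$ and makes $\delta$ countable, so $W$ is a $\Col(\om,\delta)$-extension of $V$. Also $W'\sub W$ and $H(\lambda)^{W'}=H(\lambda)^W$. We will show that $t^*$ is good in $W$, which is a contradiction.

By elementarity, $M$ has a $j(2^\lambda)$-code $d$ for a $j(2^\lambda)$-certificate for $t^*$, over the list with codes $\langle j(c_\xi)\rangle_{\xi<\nu}$. Let $\PP\in W$ be a poset whose underlying set is an ordinal ${<\lambda}$, and let $k\sub\PP$ be $W$-generic. Then $\PP\in W'$, and $W'[k]$ is an extension of $M$ by a poset of size $\leq j(2^\lambda)$ in $M$. So in $W'[k]$, the codes $d$ and $j(c_\xi)$ project to complements, and $\psi(t^*)$ holds of the sets they code. But every real of $W[k]$ has a $\PP$-name in $H(\lambda)^W$. So $W[k]$ and $W'[k]$ have the same $\HC$, and these statements are also true in $W[k]$.

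Thus in $W$, for every infinite $\mu<\lambda$, the set coded by $d$ is a $\mu$-certificate for $t^*$ over the list coded by $\langle j(c_\xi)\rangle_{\xi<\nu}$. This list is $\Avec^W$. For let $c_\xi=(T,U)$. In $W$, the sets $p[T]$ and $p[U]$ are complementary, we have $p[T]\sub p[j(T)]$ and $p[U]\sub p[j(U)]$, and $p[j(T)]\cap p[j(U)]=\emptyset$. So $p[j(T)]=p[T]$.

In $W$, $\lambda$ is an uncountable strong limit, so $\beth_\om\leq\lambda$. Hence we have found a local certificate, which finishes case \ref{case:local}. In case \ref{case:global}, the choice of $\lambda$ ensures that all the sets involved are uB in $W$. So we have found a certificate, by Fact \ref{fact:uB}(\ref{item:elem}) applied in $W$.
\end{proof}

The following is also a consequence of Poveda's work. We include the short proof.

\begin{cor}\label{cor:countable}
Assume $\PCW$ and that there is a supercompact cardinal. Then there are only countably many canonical subsets of $\om$.
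\end{cor}
\begin{proof}
Otherwise, for infinite $\beta<\om_1$ let $t_\beta$ be the $\beta$th one. Apply Theorem \ref{tm:coherence} with the formula $\psi_1$ of Lemma \ref{lem:canonical} and all $A_\xi=\emptyset$. For $\beta<\gamma$ in some club we get $t_\beta=t_\gamma\rest\beta=t_\gamma$, a contradiction.
\end{proof}

\section{The obstruction}

\subsection{Relativized mice}

We now prove the main result, first in a form which covers both notions of uniqueness.

\begin{tm}\label{tm:main}
Assume $\PCW$ and let $\mathscr{C}$ be cofinal. Suppose that either:
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{main:local} $\psi$ has local uniqueness, and some $\delta$ is $\beth_\om(\delta)$-supercompact, or
\item\label{main:global} $\psi$ has global uniqueness, and there is a supercompact cardinal.
\end{enumerate}
Then there is a list $\Avec$ of length $\om_1$, with entries in $\mathscr{C}$, such that for club many $\beta<\om_1$, there is no $\Avec\rest\beta$-model \textup{(}in case \ref{main:global}, no large $\Avec\rest\beta$-model\textup{)} whose theory has a certificate over $\Avec\rest\beta$.
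\end{tm}
\begin{proof}
In case \ref{main:global}, read ``model'' as ``large model'' throughout. We define $\Avec$ and a set $S\sub[\om,\om_1)$ by recursion. For $n<\om$, let $A_n\in\mathscr{C}$ be arbitrary.

Let $\om\leq\beta<\om_1$, and suppose we have $\Avec\rest\beta$. Put $\beta\in S$ iff there is an $\Avec\rest\beta$-model whose theory has a certificate over $\Avec\rest\beta$. If so, choose such a model $N_\beta$, let $t_\beta$ be its theory, and choose a certificate $B_\beta$ for $t_\beta$. By taking a hull, we may assume that every element of $N_\beta$ is definable from ordinals ${<\beta}$. If $\beta\notin S$, let $t_\beta=B_\beta=\emptyset$. Let $z_\beta$ be a real which codes a bijection $\om\to\beta$, the set $t_\beta$, and whether $\beta\in S$. Let $D_\beta$ be given by Lemma \ref{lem:Skolem} for $\Avec\rest\beta$, $B_\beta$ and $z_\beta$. Finally, choose $A_\beta\in\mathscr{C}$ with $(A_\beta)_0=D_\beta$.

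We must show that $S$ is nonstationary, so suppose otherwise. By Theorem \ref{tm:coherence}, there are an $\om_1$-theory $t$ and a club $C$ such that $t\rest\beta=t_\beta$ for all $\beta\in S\cap C$.

\begin{clmtwo}\label{clm:limit}
There is an $\Avec$-model $N$ such that $t^N=t$ and every element of $N$ is definable over $N$ from ordinals ${<\om_1}$.
\end{clmtwo}
\begin{proof}
For $\beta<\gamma$ in $S\cap C$ we have $t_\gamma\rest\beta=t_\beta$. So there is a unique elementary $\pi_{\beta\gamma}:N_\beta\to N_\gamma$ which is the identity on $\beta$, and these maps commute. Let $N$ be the direct limit, with limit maps $\pi_\beta:N_\beta\to N$. Every countable subset of $N$ is contained in some $\rg(\pi_\beta)$. So $N$ is wellfounded and $<^N$ is a wellorder, and we take $N$ to be transitive. By induction on $\xi$, we have $\pi_\beta(\xi)=\xi$ for all $\xi<\beta$. It follows that $\dot c^N$ has length $\om_1$, that $t^N=t$, and that $N$ is the hull of $\om_1$.

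It remains to check clause \ref{item:correct} of Definition \ref{dfn:model}. Let $(x,f)$ be a branch through $T^N_\xi$. Choose $\beta\in S\cap C$ with $\xi<\beta$ and $\rg(f)\sub\rg(\pi_\beta)$. Then $(x,\pi_\beta^{-1}\circ f)$ is a branch through $T_\xi^{N_\beta}$, so $x\in A_\xi$. Likewise for $U_\xi^N$.
\end{proof}

Let $\delta=\dot\delta^N$. The code $(T^N_\xi,U^N_\xi)$ defines $A_\xi\cap N$ in $N$, so
\[ \Avec^N=\langle A_\xi\cap N\rangle_{\xi<\om_1}\in N.\]
By Lemma \ref{lem:Skolem}(\ref{item:read}), $z_\beta$ and $B_\beta\cap N$ are read off from $A_\beta\cap N$, uniformly in $\beta$. So $\om_1^N=\om_1$, and $N$ contains $S$ and the sequences $\langle t_\beta\rangle_{\beta\in S}$ and $\langle B_\beta\cap N\rangle_{\beta\in S}$. Since $S$ is stationary, it is stationary in $N$.

\begin{clmtwo}\label{clm:inside}
In $N$, these objects and $\delta$ satisfy the hypotheses of Theorem \ref{tm:coherence}.
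\end{clmtwo}
\begin{proof}
Let $\mu=\beth_{\om+1}(\delta)^N$ and $\beta\in S$. We first show that in $N$, $B_\beta\cap N$ is a $\mu$-certificate for $t_\beta$ over $\Avec^N\rest\beta$. Since $B_\beta=((A_\beta)_0)_0$, the $\mu$-code for $A_\beta\cap N$ gives one for $B_\beta\cap N$. Suppose that in $N$, some condition $p$ in a poset $\PP$ of size $\leq\mu$ forces that $\psi(t_\beta)$ fails for the reinterpreted sets.

Let $\bar N$ be the transitive collapse of a countable elementary substructure of $N$ which includes $(\beta+1)\cup\{\PP,p,t_\beta\}$. The collapse fixes $t_\beta$. Let $g\in V$ be $\bar N$-generic for the collapse of $\PP$, containing the collapse of $p$, and let $K=\bar N[g]$. For $\xi\leq\beta$, the collapses of $T^N_\xi$ and $U^N_\xi$ project to complements in $K$. They also project into $A_\xi$ and its complement respectively. So the collapsed code defines $A_\xi\cap K$ in $K$. In particular $D_\beta\cap K\in K$. By Lemma \ref{lem:Skolem}(\ref{item:sub}), the structure in which $\psi(t_\beta)$ was forced to fail is an elementary substructure of $\Hh(\Avec\rest\beta,B_\beta)$. But $\psi(t_\beta)$ holds there, a contradiction.

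This suffices in case \ref{main:local}. In case \ref{main:global}, work in $N$, where $\delta$ is supercompact and $\PCW$ holds. Every set with a $\delta$-code $c$ is uB: given $\eta\geq\delta$, if $i$ witnesses that $\delta$ is $\eta$-supercompact, then $i(c)$ is an $\eta$-code for the same set. So our $\mu$-certificates are certificates, by Fact \ref{fact:uB}(\ref{item:elem}).
\end{proof}

Since $N\sats\ZFC$, we can apply Theorem \ref{tm:coherence} in $N$. We get $t',C'\in N$ such that $C'$ is club in $\om_1$ and $t'\rest\beta=t_\beta$ for all $\beta\in S\cap C'$. The set $S\cap C\cap C'$ is unbounded, so $t'=t$. Thus $t^N\in N$.

By Claim \ref{clm:limit}, $t^N$ is then definable over $N$ from some $s\in\om_1^{<\om}$. So there is $m$ such that for all $n<\om$,
\[ N\sats\varphi_m(\langle n\rangle\conc s)\iff(n,\langle n\rangle\conc s)\notin t^N.\]
Taking $n=m$ gives a contradiction.
\end{proof}

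\begin{tm}\label{tm:no_mice}
Assume $\PCW$ and that some $\delta$ is $\beth_\om(\delta)$-supercompact. Fix a hierarchy which satisfies comparison. Then there is a list $\Avec$ of length $\om_1$, consisting of self-justifying uB sets, such that for club many $\beta<\om_1$, no minimal $\Avec\rest\beta$-premouse has a uB $\om_1$-strategy.
\end{tm}
\begin{proof}
Apply case \ref{main:local} of Theorem \ref{tm:main} to the formula of Lemma \ref{lem:comparison}. A uB set coding an $\om_1$-strategy for a minimal $\Avec\rest\beta$-premouse $P$ would be a certificate for $t^P$ over $\Avec\rest\beta$.
\end{proof}

\begin{tm}\label{tm:no_canonical}
Assume $\PCW$ and that there is a supercompact cardinal. Then there is a list $\Avec$ of length $\om_1$, consisting of self-justifying uB sets, such that for club many $\beta<\om_1$, no large $\Avec\rest\beta$-model has a theory which is canonical over $\Avec\rest\beta$.
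\end{tm}
\begin{proof}
Apply case \ref{main:global} of Theorem \ref{tm:main} to the formula $\psi_0$ of Lemma \ref{lem:canonical}.
\end{proof}

\subsection{Weak extender models}

In Theorem \ref{tm:main}, the relativization was used to make $N$ capture the relevant strategies. We finish by showing that a model which is close to $V$ captures them generically, without any such help.

\begin{dfn}
Let $N$ be an inner model of $\ZFC$ and $\delta$ be inaccessible. Then $N$ has:
\begin{enumerate}[label=--]
\item the \emph{$\delta$-cover property} iff every subset of $N$ of size ${<\delta}$ is included in an element of $N$ of size ${<\delta}$,
\item the \emph{$\delta$-approximation property} iff $N$ contains every set $X\sub N$ such that $X\cap a\in N$ for all $a\in N$ of size ${<\delta}$,
\item the \emph{$\delta$-genericity property} iff $N[z]$ is a set generic extension of $N$, for every bounded $z\sub\delta$.
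\end{enumerate}
\end{dfn}

The first two properties are due to Hamkins \cite{hamkins}, and hold for every weak extender model for the supercompactness of $\delta$. For the third, see \cite[\S6]{notes}.

\begin{lem}\label{lem:capture}
Suppose that $\delta$ is inaccessible, $N$ has these three properties, and $\PCW$ holds in $V$ and in $N$. Let $D$ be uB. Then there is a bounded $z\sub\delta$ such that $D\cap N[z]$ is in $N[z]$ and is uB there.
\end{lem}
\begin{proof}
Fix a regular $\eta>\delta$ such that for every bounded $z\sub\delta$, the model $N[z]$ is an extension of $N$ by a poset of size ${<\eta}$, and satisfies that all $\eta$-homogeneous sets are uB. This is possible by Fact \ref{fact:uB}(\ref{item:hom}), as there are only set many such $z$. Let $\langle\mu_s\rangle_{s\in\om^{<\om}}$ be an $\eta$-complete homogeneity system for $D$. Let $j_s:V\to M_s$ be the ultrapower maps, and $j_{st}:M_s\to M_t$ the connecting maps.

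For each real $x\notin D$, choose an infinite descending sequence of ordinals of the direct limit along $x$. For each term of that sequence, choose a representative in some $M_{x\rest n}$ with $n\geq1$. For $s\neq\emptyset$, let $b_s$ be the set of all representatives chosen in $M_s$. Then $|b_s|\leq2^{\aleph_0}<\delta$, so $b_s\in M_s$. By the cover property of $j_s(N)$ in $M_s$, there is a set of ordinals $a_s\in j_s(N)$ of ordertype ${<\delta}$ with $b_s\sub a_s$. Fix $\theta$ with $a_s\sub\theta$ for all $s$, and let $Z\in N$ be the set of subsets of $\theta$ in $N$ of ordertype ${<\delta}$. Put
\[ u_s=\langle j_{s\rest k,s}(a_{s\rest k})\rangle_{1\leq k\leq|s|}
\quad\text{and}\quad
\nu_s=\{X\in N\mid X\sub Z^{|s|}\text{ and }u_s\in j_s(X)\}.\]

Each $\nu_s$ is the restriction to $N$ of an $\eta$-complete ultrafilter. So if $a\in N$ is a family of fewer than $\delta$ subsets of $Z^{|s|}$, there is $u\in Z^{|s|}$ such that $\nu_s\cap a=\{X\in a\mid u\in X\}$, and this set is in $N$. By approximation, $\nu_s\in N$. Also $\nu_t$ projects to $\nu_s$ when $s\sub t$, since $u_t\rest|s|=j_{st}(u_s)$.

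Let $k_s:\Ult(N,\nu_s)\to j_s(N)$ be the factor map, given by $k_s([f])=j_s(f)(u_s)$. These maps commute with the connecting maps. So if $x\in D$, the direct limit of the models $\Ult(N,\nu_{x\rest n})$ embeds into a wellfounded model, and is wellfounded. On the other hand, $\delta\cup\{a_s\}\sub\rg(k_s)$, and so $b_s\sub a_s\sub\rg(k_s)$. So if $x\notin D$, the descending sequence chosen for $x$ pulls back, and that direct limit is illfounded.

By the cover property, there is a sequence $\langle w_\zeta\rangle_{\zeta<\gamma}\in N$, with $\gamma<\delta$, in which every $\nu_s$ occurs. Let $z$ be a bounded subset of $\delta$ coding a function $s\mapsto\zeta(s)$ such that $\nu_s=w_{\zeta(s)}$. Then $\langle\nu_s\rangle_{s\in\om^{<\om}}\in N[z]$. By the L\'evy--Solovay argument, each $\nu_s$ generates an $\eta$-complete ultrafilter in $N[z]$, and every ordinal valued function on $Z^{|s|}$ in $N[z]$ agrees almost everywhere with one in $N$. So the resulting system witnesses in $N[z]$ that $D\cap N[z]$ is $\eta$-homogeneous, and hence uB.
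\end{proof}

\begin{tm}\label{tm:wem}
Assume $\PCW$ and let $\delta$ be inaccessible. Let $N$ be an inner model of $\ZFC+\PCW+$``there is a supercompact cardinal'' with the $\delta$-cover, $\delta$-approximation and $\delta$-genericity properties. Then some $x\sub\om$ in $N$ is not canonical.
\end{tm}
\begin{proof}
By Corollary \ref{cor:countable} applied in $N$, there is $x\sub\om$ in $N$ which is not canonical in the sense of $N$. Suppose that $x$ is canonical in $V$. Let $\varphi(x)$ say ``$B=C^\#$ for some $C$ such that $x$ is ordinal definable in $L(C,\RR)$'', and fix a uB set $B$ such that $(\HC,\in,B)\sats\varphi(x)$. Let $D$ be given by Lemma \ref{lem:Skolem} for $B$ and the constantly empty list of length $\om$, and let $z$ be given by Lemma \ref{lem:capture} for $D$. Then $B\cap N[z]$ is uB in $N[z]$, and
\[ (\HC^{N[z]},\in,B\cap N[z])\sats\varphi(x).\]
By Fact \ref{fact:uB}(\ref{item:abs}) applied in $N$, there is such a uB set in the sense of $N$. So $x$ is canonical in $N$, a contradiction.
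\end{proof}

\end{document}
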